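\documentclass[12pt]{iopart}
\expandafter\let\csname equation*\endcsname\relax
\expandafter\let\csname endequation*\endcsname\relax
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\providecommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\sX}{\mathsf X}
\newcommand{\sU}{\mathsf U}
\newcommand{\df}{\mathsf d}
\newcommand{\db}{\bar{\mathsf d}}
\newcommand{\vs}{\varsigma}

\begin{document}
\title{Effective Floquet-Gibbs states in the thermodynamic limit: a proof from the microscopic dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rapidly driven many-body system in weak contact with a heat bath has been conjectured to relax to the Gibbs state of a truncated Floquet Hamiltonian, provided that dissipation is faster than heating. The conjecture was based on Redfield calculations for six spins. We prove it for spin lattices of any size and dimension, at every positive temperature, with the distance between states measured by the relative entropy per site. The proof treats the exact dynamics of the spins and their bosonic baths. It makes no Born, Markov or rotating-wave approximation and assumes no mixing property. The error bound holds at all late times, for every initial state of the spins, and at a coupling strength independent of the system size. At high temperature the error can be made exponentially small in the driving frequency. Without driving, the result gives a thermalization theorem at size-independent coupling.
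\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

A small quantum system coupled very weakly to a heat bath relaxes to its Gibbs state~\cite{davies}. For a periodically driven many-body system two things stand in the way of a similar statement. The driving supplies energy, so that there is no equilibrium to relax to. In addition, the level spacings are exponentially small in the number of sites $N$, so that the rotating-wave approximation (RWA) fails at any fixed system-bath coupling $\lambda$~\cite{hone}.

At a high driving frequency $\Omega$ the first obstacle is weak. An isolated system then absorbs energy exponentially slowly, and a truncation of the Magnus series is almost conserved~\cite{kms,mks,adhh}. Building on this fact and on Ref.~\cite{smm}, Shirai \textit{et al.}~\cite{shirai} proposed that the asymptotic state of the open system is close to the Gibbs state of the truncated series, which they named the effective Floet-Gibbs state. Their conditions are:
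\begin{itemize}
\item[] (1) the heating time greatly exceeds the relaxation time $\tau_{\rm relax}\propto\lambda^{-2}$;
\item[] (2) the driving terms at different times commute;
\item[] (3) the cutoff frequency $\omega_c$ of the bath is far below $\Omega$, or the driving commutes with the system-bath interaction.
\end{itemize}
They supported the conjecture by solving the Redfield equation for a chain of six spins. Later work developed the picture through master equations, high-frequency expansions and numerics~\cite{review,ikeda,cheng,wanckel}. We know of no proof for a large system.

Even without driving, the rigorous results do not reach this regime. Scandi and Alhambra~\cite{scandi} derived a master equation with detailed balance beyond the RWA, and Slezak \textit{et al.}~\cite{slezak} used it to prove thermalization at high temperature. Ding, Li and Zhang~\cite{dlz} treat chains at any temperature, with bath qubits that are repeatedly reset. These works control the global trace distance, at the price of a coupling that vanishes as $N\to\infty$. Ikeuchi and Mori bound the error of a Lindblad equation in the thermodynamic limit, assuming a property of the dynamics that they call accelerated dissipation~\cite{im1}. Their time-uniform bound depends on the dimension of the Hilbert space, and they leave uniformity in both time and size open~\cite{im2}.

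This leads to two questions:
\begin{itemize}
\item \textit{Does the exact dynamics approach the effective Floet-Gibbs state when the size and the time are arbitrarily large at fixed coupling?}
\item \textit{Does this remain true at low temperature, where relaxation can be very slow?}
\end{itemize}

We answer both in the affirmative for the relative entropy per site. The strategy goes back to Holley's treatment of the stochastic Ising model~\cite{holley}. The free-energy density is bounded and can hardly increase, so at some time the entropy production must be small. A state with small entropy production has nearly minimal free energy. For Lindblad equations with exact detailed balance, Bergamaschi, Chen and Vazirani~\cite{bcv} showed that almost stationary states obey approximate detailed balance and minimize the free energy locally; see also Ref.~\cite{wyc}. Our main new step is a free-energy balance for the exact, driven, non-Markovian evolution, with an error per site independent of $N$. We combine it with a size-independent bound of the free-energy density by the entropy production.

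Sections~\ref{model} and~\ref{efg} define the model and the effective Floquet-Gibbs state. Section~\ref{condition} states the theorem, and Sec.~\ref{chain} checks its hypotheses for the spin chain of Ref.~\cite{shirai}. The free-energy balance is derived in Sec.~\ref{balance}. The proof is completed in Sec.~\ref{anyT} for arbitrary temperature and in Sec.~\ref{highT} for high temperature. Section~\ref{conclusion} discusses limitations, and the appendices contain auxiliary estimates.

\section{Driven spin lattices coupled to heat baths}
\label{model}

We consider $N$ spins $1/2$ on a $d$-dimensional cube with open or periodic boundaries, and set $\hbar=1$. In the interaction picture of the baths the total Hamiltonian is
\begin{equation}
H(t)=H_{\rm S}(t)+\lambda\sum_a X_a(t)\,\phi_a(t),\qquad 0<\lambda\le1 .
\label{eq:H}
\end{equation}
Both $H_{\rm S}(t)$ and $X_a(t)$ have period $T=2\pi/\Omega$, and their time averages are $\bar H$ and $\bar X_a$. On-site driving fields with amplitude of order $\Omega$ are assumed to have been removed by passing to a periodic rotating frame, as in Ref.~\cite{shirai}. This is the origin of the time dependence of $X_a$.

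The letter $P$ always denotes a single-site Pauli operator, and $Q$ a product of such operators on distinct sites. Let $|Q|$ be the size of the smallest connected set containing the support of $Q$. Let $|Q|_i$ be the same quantity when the set must also contain site $i$. For $A=\sum_QA_QQ$ we put
\begin{equation}
\|A\|_\mu=\max_i\sum_{Q:\,i\in{\rm supp}\,Q}|A_Q|e^{\mu|Q|},\qquad
\|A\|_{\mu,i}=\sum_Q|A_Q|e^{\mu|Q|_i}.
\end{equation}
The second norm is submultiplicative. The operator, Hilbert-Schmidt and trace norms are written $\|\cdot\|$, $\|\cdot\|_{\rm HS}$ and $\|\cdot\|_{\rm tr}$. We fix constants $k_0\ge1$ and $0<\vartheta\le1$ and make three assumptions.

\begin{itemize}
\item[] (A1) \textit{Locality.} $H_{\rm S}(t)$ is traceless and piecewise continuous, and the unit of energy is such that $\|H_{\rm S}(t)\|_6\le1$. Each $X_a(t)$ is Hermitian, acts on one site, has norm at most one, and is Lipschitz in $t$ with constant $\zeta\Omega$, where $0\le\zeta\le k_0$. Each site has at most $k_0$ baths.

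\item[] (A2) \textit{Baths.} The $\phi_a$ are independent Gaussian boson fields of zero mean at inverse temperature $0<\beta<\infty$, with $\langle\phi_a(t)\phi_a(0)\rangle=C(t)$. Thus $\hat C(\omega)=\int e^{i\omega t}C(t)dt$ obeys $\hat C(-\omega)=e^{-\beta\omega}\hat C(\omega)$. We require
\begin{equation}
\hat C(\omega)\ge k_0^{-1}e^{-k_0|\omega|},\qquad
B:=1+C(0)+\int(1+|t|)^\vartheta|C(t)|dt<\infty .
\label{eq:bath}
\end{equation}

\item[] (A3) \textit{Generation.} Every $P$ is a polynomial in the operators $\ad_{\bar H}^k\bar X_a$, where $\ad_{\bar H}=[\bar H,\cdot\,]$, $0\le k\le k_0$, and $a$ lies within distance $k_0$ of $P$. The degree, the number of terms and the moduli of the coefficients are at most $k_0$.
\end{itemize}

Assumption (A1) covers all bounded finite-range interactions. Assumption (A3) is a local algebraic condition, which rules out a conserved charge that the baths cannot change. It holds, for example, if each spin is coupled through two linearly independent time-averaged components. One bath per site can suffice, as we show in Sec.~\ref{chain}.

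At time zero the spins are in an arbitrary state, uncorrelated with the thermal baths. We write $\rho(t)$ for their exact reduced density matrix. The symbols $K$ (large) and $c$ (small) denote positive constants that may change from line to line. They depend only on $d,\beta,\vartheta,k_0$, and in particular not on $N,t,\lambda,\Omega$ or $B$.

\section{Effective Floquet-Gibbs states}
\label{efg}

Let $\Theta_k^{[t]}(s)$ be the $k$-th Magnus term of $H_{\rm S}$ on $[t,t+s]$, so that the propagator is formally $\exp(-i\sum_k\Theta_k^{[t]}(s))$~\cite{blanes}. Following Ref.~\cite{shirai}, but with an explicit truncation order, we define
\begin{equation}
H_{\rm F}^{[t](n)}=\frac1T\sum_{k=1}^n\Theta_k^{[t]}(T),\qquad
\rho_{\rm EFG}(t)=\frac{e^{-\beta H_{\rm F}^{[t](n)}}}{\Tr e^{-\beta H_{\rm F}^{[t](n)}}},\qquad
n=\Big\lfloor\frac{\Omega}{200}\Big\rfloor .
\end{equation}
The assumptions are invariant under shifts of time. In the proofs we therefore reset the clock so that the expansion starts at zero, and abbreviate
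\begin{equation}
H_*=H_{\rm F}^{[0](n)},\qquad \sigma=\rho_{\rm EFG}(0),\qquad
\alpha_z(A)=e^{izH_*}Ae^{-izH_*},\qquad b=\frac1{100}.
\end{equation}
The next lemma is a version of the known prethermalization estimates~\cite{kms,mks,adhh}. The form needed here is proved in \ref{app:magnus}.

\begin{lemma}
\label{lem:magnus}
Let $T\le b$. Then $\|H_*\|_5\le4$ and $\|H_*-\bar H\|_5\le KT$, and the following hold.

(i) There is a periodic Hermitian $W(t)$ with $\|W(t)\|_4\le K2^{-n}$ such that $H_{\rm S}-W$ has the propagator $U_*(t,0)=Y(t)e^{-iH_*t}$, where $Y$ is periodic and $Y(0)=1$.

(ii) Evolution with $H_{\rm S}(t)$ from $0$ to $T$ changes the expectation of $H_*$ by at most $KN2^{-n}T$.

(iii) Let $\hat X_a(t)=Y^\dagger(t)X_a(t)Y(t)$, and let $i$ be the site of bath $a$. For $|z|\le2b$,
\begin{equation}
\|\alpha_z(\hat X_a)\|_{3,i}\le K,\quad
\|\alpha_z(\partial_t\hat X_a)\|_{3,i}\le K(1+\zeta\Omega),\quad
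\|\hat X_a-X_a\|_{3,i}\le KT .
\label{eq:dressed}
\end{equation}
\end{lemma}

We expand $\hat X_a(t)=\sum_me^{-im\Omega t}X_{a,m}$ and call the terms with $m\ne0$ sidebands. By Eq.~(\ref{eq:dressed}),
\begin{equation}
\|\alpha_z(X_{a,m})\|_{3,i}\le\frac K{1+|m|},\qquad |z|\le2b .
\label{eq:fourier}
\end{equation}

The trace distance used in Ref.~\cite{shirai} cannot stay small as $N\to\infty$. Already for identical independent spins, any nonzero single-spin deviation drives it to its maximum. We use instead the relative entropy per site,
\begin{equation}
\cF(\rho)=\frac1ND(\rho\|\sigma)=\frac1N\Tr\rho(\ln\rho-\ln\sigma),\qquad 0\le\cF\le K .
\end{equation}
This is $\beta$ times the excess free-energy density. It controls observables through the Gibbs variational principle: for Hermitian $O$ and real $h$,
\begin{equation}
\frac hN\Tr\rho O\le\cF(\rho)+\frac1N\ln\frac{\Tr e^{-\beta H_*+hO}}{\Tr e^{-\beta H_*}} .
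\end{equation}
As $\cF\to0$, the density of an extensive observable thus approaches its Gibbs value wherever the limiting free energy is differentiable in the conjugate field.

\section{Conditions for the approach to the effective Floquet-Gibbs state}
\label{condition}

The strength of the sideband transitions is measured by
\begin{equation}
\epsilon_{\rm sb}=\Big(\zeta+\frac1\Omega\Big)^2\sup_{m\ne0,\ \omega\in\mathbb R}\frac{e^{-b|\omega|}\,\hat C(\omega+m\Omega)}{m^2}.
\end{equation}
With $\kappa=\vartheta/(4d+4)$, the small parameters of the problem are
\begin{equation}
\epsilon=B^2\lambda^\kappa+\frac{2^{-n}}{\lambda^2}+\epsilon_{\rm sb},\qquad
\epsilon_t=\epsilon+\frac1{\lambda^2t}.
\label{eq:eps}
\end{equation}

\begin{theorem}
Assume (A1)--(A3). There are constants $K,c>0$, depending only on $d,\beta,\vartheta,k_0$, such that the following holds for all $\Omega\ge K$, all $N$, all initial states of the spins and all $t>0$.

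(a) At every temperature,
\begin{equation}
\frac1ND\big(\rho(t)\|\rho_{\rm EFG}(t)\big)\le K\Big[\ln\Big(2+\frac1{\epsilon_t+1/\Omega}\Big)\Big]^{-1/(3d)} .
\end{equation}

(b) There is $\beta_0>0$, depending only on $d$, such that for $\beta\le\beta_0$
\begin{equation}
\frac1ND\big(\rho(t)\|\rho_{\rm EFG}(t)\big)\le K\epsilon_t^{\,c} .
\end{equation}
\end{theorem}

The first term of $\epsilon$ expresses weak coupling. The second is the bound on the heating rate divided by the relaxation rate, and it is small under condition (1). The third is small under either alternative of condition (3), as the next section shows. Condition (2) is not needed for driving of bounded amplitude. For strong on-site fields it is replaced by the periodicity of the rotating frame.

If $H_{\rm S}$ and $X_a$ are constant, then $H_*=H_{\rm S}$ and we may let $\Omega\to\infty$. The theorem then gives thermalization of an undriven lattice, with $\epsilon_t=B^2\lambda^\kappa+1/(\lambda^2t)$ and no dependence on $N$.

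\section{Spin chain model}
\label{chain}

The chain of Ref.~\cite{shirai} has the laboratory Hamiltonian
\begin{equation}
h_z\sum_iS_i^z-g\sum_iS_i^xS_{i+1}^x+(h_x+\xi\cos\Omega t)\sum_iS_i^x ,
\end{equation}
with $h_z\ne0$ and $\xi/\Omega=2/3$. Each spin is coupled to one bath, through either $S_i^x$ or $S_i^x+S_i^y$. The rotation $\exp[-i(\xi/\Omega)\sin\Omega t\sum_iS_i^x]$ brings the model to the form (\ref{eq:H}). Assumption (A1) holds with $\zeta=0$ for the first coupling and $\zeta=2/3$ for the second.

The baths are Ohmic, so that
\begin{equation}
\hat C(\omega)=\frac{2\tilde\gamma\,\omega\,e^{-|\omega|/\omega_c}}{1-e^{-\beta\omega}} .
\end{equation}
The second derivative of $\hat C$ is a finite measure, which gives $C(t)=O(t^{-2})$. Hence (A2) holds with $\vartheta=1/2$. For fixed $\tilde\gamma$ and $\omega_c$ bounded below, $k_0$ can be chosen independently of $\omega_c$, and $B$ grows at most polynomially with $\omega_c$.

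To verify (A3), let $J_0=J_0(2/3)\ne0$ be the value of the Bessel function. Time averaging multiplies $S^y$ and $S^z$ by $J_0$. For both couplings $\bar X_i$ is then a nonzero multiple of $P_i^u=\cos\varphi\,P_i^x+\sin\varphi\,P_i^y$ for some $\varphi$. With $P_i^w=-\sin\varphi\,P_i^x+\cos\varphi\,P_i^y$ we find
\begin{equation}
[\bar H,P_i^u]=ih_zJ_0P_i^w+i\sin\varphi\,P_i^z\Big(h_x-g\sum_{j=i\pm1}S_j^x\Big).
\end{equation}
The maps $A\mapsto(A+P_j^uAP_j^u)/2$ for $j=i\pm1$ replace $S_j^x$ by $\frac12\cos\varphi\,P_j^u$. Since $P_i^z=-iP_i^uP_i^w$, they turn the commutator into $i(h_zJ_0-iFP_i^u)P_i^w$, where $F$ is a real polynomial in $P^u_{i\pm1}$. The bracket is a function of commuting operators $P_j^u$, and its eigenvalues have modulus at least $|h_zJ_0|$. Its inverse is a polynomial in the same operators. We thus obtain $P_i^w$ and then $P_i^z$, which proves (A3).

Finally, $\hat C(\omega)\le K(1+|\omega|)e^{-|\omega|/\omega_c}$ gives
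\begin{equation}
\epsilon_{\rm sb}\le K\Big(\zeta+\frac1\Omega\Big)^2\Omega\,e^{-\Omega\min\{b/2,\,1/\omega_c\}} ,
\label{eq:ohmic}
\end{equation}
where $K$ now also depends on $\tilde\gamma$. For fixed $\omega_c$ this is exponentially small in $\Omega$. For a coupling that commutes with the driving, $\zeta=0$ and $\epsilon_{\rm sb}\le K/\Omega$ however large $\omega_c$ is. These are the two alternatives of condition (3).

As an example, fix the bath and take $\lambda^2=2^{-n/2}$ and $t\ge2^n$. Part (b) then gives an error exponentially small in $\Omega$, for chains of any length.

\section{Asymptotic states: Free-energy balance at finite dissipation}
\label{balance}

We now begin the proof. Since $\cF\le K$, we may assume $\epsilon_t\le1/4$. Then $B^2\lambda^\kappa\le1$ and $e^{-b\Omega}\le2^{-n}\le\lambda^2$. We divide the time before the observation into windows, counted backwards. Their length $\tau$ is a multiple of $T$ with
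\begin{equation}
\lambda^{-1/(3d+3)}\le\tau\le2\lambda^{-1/(3d+3)} .
\label{eq:tau}
\end{equation}
By periodicity, any one window can be taken to be $[-\tau,0]$, with the evolution starting at some $t_0\le-\tau$.

\subsection{Locality and entropy}

For an operator $G$ on the spins we use a Lipschitz constant of the type introduced in Ref.~\cite{w1}, and its maximum along the effective evolution:
\begin{equation}
\Lip G=\max_P\|[P,G]\|,\qquad \Lip_\tau G=\sup_{|u|\le\tau}\Lip\alpha_u(G).
\end{equation}
Let $\mathbb E_S$ be the average over conjugation by the Pauli strings on a set $S$. Given a site $i$, let $A^{[r]}=\mathbb E_{\{j:\,\dist(i,j)>r\}}A$. We call $A$ \textit{$\tau$-local at $i$} if $\|A\|\le K$ and $\|A-A^{[r]}\|\le Ke^{-cr/\tau}$ for all $r\ge0$. Here $A$ may also act on the baths. Operators with $\|A\|_{2,i}\le K$ are 1-local. \ref{app:local} establishes three facts for any $\tau\ge1$.

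\begin{itemize}
\item[] (L1) A 1-local spin operator, evolved for a time at most $2\tau$ with $H_*$, $H_{\rm S}-W$ or the total Hamiltonian, is $\tau$-local.

\item[] (L2) If $A$ is $\tau$-local at $i$, then $\|[A,G]\|\le K\tau^d\Lip G$. For $0<\eta\le K$ there is also a splitting $G=G'+G''$, the same for all such $A$, with
\begin{equation*}
\|G'\|\le K\tau^d\eta^{-1/2}\Lip G,\qquad\|[A,G'']\|\le K\tau^d\eta^{1/2}\Lip G .
\end{equation*}

\item[] (L3) For each site $j$, let $\cM_j$ be a superposition, of total absolute weight at most $w$, of maps $G\mapsto A[A',G]A''$ with spin operators $A,A',A''$ that are $\tau$-local at $j$. For any $\tau$-local spin operator $O$,
\begin{equation*}
\sum_j\|[O,\cM_jG]-\cM_j[O,G]\|\le Kw\tau^{2d}\Lip G .
\end{equation*}
\end{itemize}

Errors in expectation values are converted into errors in free energy by the following lemma, proved in \ref{app:entropy}.

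\begin{lemma}
\label{lem:entropy}
For every state $\rho$, $\tau\ge1$ and $0<\delta\le1$ there is a Hermitian $G$ with $\Lip_\tau G\le K\ln(2\tau/\delta)$ such that, for all states $\rho'$,
\begin{equation}
\cF(\rho)\le\cF(\rho')+\frac1N\Tr G(\rho-\rho')+\delta .
\end{equation}
\end{lemma}

For $\tau=1$ this is a form of the Wasserstein continuity of the entropy~\cite{dt}. The point of the lemma is the logarithmic dependence on $\tau$. The spreading of operators would give a factor $\tau^d$, which is too large for correlations that decay as slowly as those of the Ohmic bath.

\subsection{The exact evolution over one window}

We multiply the coupling inside the window by $\theta\in[0,1]$ and leave it unchanged at earlier times. Let $\varrho_\theta$ be the resulting spin state at the end of the window. Then $\varrho_1$ is the true state, and $\varrho_0$ is the state at the beginning of the window evolved unitarily with $H_{\rm S}(t)$.

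We compare the dependence on $\theta$ with a coarse-grained generator of the type used in Ref.~\cite{schaller}. Put $C_m(s)=e^{im\Omega s}C(s)$ and $\cL=\sum_{a,m}\cL_{a,m}$, where for Hermitian $G$
\begin{equation}
\cL_{a,m}^\dagger G=\int_{-\tau}^0\!du\int_{-\tau}^u\!du'\,C_m(u-u')\,[\alpha_u(X_{a,m}^\dagger),G]\,\alpha_{u'}(X_{a,m})+{\rm h.c.}
\label{eq:L}
\end{equation}
Define
\begin{align}
A_{a,m}(\omega)&=\int_{-\tau}^0e^{i\omega u}\alpha_u(X_{a,m})\,du,\nonumber\\
I_{a,m}&=\int_{-\tau}^0\!du\int_{-\tau}^u\!du'\,C_m(u-u')\,\alpha_u(X^\dagger_{a,m})\,\alpha_{u'}(X_{a,m}).
\end{align}
Since $\overline{C_m(s)}=C_m(-s)$, Eq.~(\ref{eq:L}) has the Lindblad form (indices suppressed)
\begin{equation}
\cL_{a,m}^\dagger G=\tfrac12[I-I^\dagger,G]+\int\frac{d\omega}{2\pi}\hat C(\omega+m\Omega)\Big(A^\dagger GA-\tfrac12\{A^\dagger A,G\}\Big).
\label{eq:lindblad}
\end{equation}

\begin{lemma}
\label{lem:window}
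For every Hermitian $G$,
\begin{equation}
\big|\Tr G(\varrho_1-e^{\lambda^2\cL}\varrho_0)\big|\le KN\lambda^2B^2\tau^{1-\vartheta}\Lip_\tau G .
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1: an exact identity.} We represent each thermal bath by a Fock vacuum~\cite{arakiwoods}. Then $\phi_a=\phi_a^-+\phi_a^+$, where $\phi_a^-=(\phi_a^+)^\dagger$ annihilates the vacuum and $[\phi_a^-(u),\phi_{a'}(u')]=\delta_{aa'}C(u-u')$. The total propagator $\sU$ is given by its Dyson series on vectors of finite boson number. It preserves the vectors on which all moments of that number are finite, and all identities below are used on this domain. If $\lambda(u)$ is the modified coupling, then
\begin{equation}
[\phi_a^-(u),\sU(s,s')]=-i\int_{s'}^s du'\,\lambda(u')C(u-u')\,\sU(s,u')X_a(u')\sU(u',s').
\label{eq:pull}
\end{equation}
This commutator has norm at most $\lambda B$. Wick's theorem is used in a related way in Refs.~\cite{nathan,scandi}.

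Let $\Psi_0$ be the product of the vacuum and a purification of the initial spin state. Put $\Psi=\sU(0,t_0)\Psi_0$, let $\langle\cdot\rangle$ be the expectation in $\Psi$, and let $\sX_a(u)=\sU(0,u)X_a(u)\sU(u,0)$. We have
\begin{equation*}
\partial_\theta\langle G\rangle=2\lambda\,{\rm Re}\sum_a\int_{-\tau}^0du\,(-i)\langle\Psi,G\,\sU(0,u)X_a(u)\phi_a(u)\sU(u,t_0)\Psi_0\rangle .
\end{equation*}
We move $\phi_a^-$ to the vacuum on the right and $\phi_a^+$ to the vacuum on the left. By Eq.~(\ref{eq:pull}) the integrand becomes
\begin{align*}
&-\int_{t_0}^u\!du'\lambda(u')C(u-u')\langle G\sX_a(u)\sX_a(u')\rangle
-\int_u^0\!du'\lambda(u')C(u'-u)\langle G\sX_a(u')\sX_a(u)\rangle\\
&+\int_{t_0}^0\!du'\lambda(u')C(u'-u)\langle\sX_a(u')G\sX_a(u)\rangle .
\end{align*}
Under the real part we may conjugate the portion $u'<u$ of the last term. Exchanging the names of the variables where $u'>u$, we obtain
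\begin{align}
\partial_\theta\Tr G\varrho_\theta=2\lambda^2\,{\rm Re}\sum_a\int_{-\tau}^0du
&\Big(2\theta\int_{-\tau}^udu'+\int_{t_0}^{-\tau}du'\Big)\nonumber\\
&\times C(u-u')\,\big\langle[\sX_a(u),G]\,\sX_a(u')\big\rangle .
\label{eq:exact}
\end{align}

\textit{Step 2: removing the baths from $\sX_a$.} For $u\in[-\tau,0]$ let
\begin{equation*}
Z_a(u)=U_*(0,u)X_a(u)U_*(u,0)=\alpha_u(\hat X_a(u)).
\end{equation*}
With $A_s=U_*(s,u)X_a(u)U_*(u,s)$, Duhamel's formula reads
\begin{equation*}
Z_a(u)-\sX_a(u)=i\int_u^0ds\,\sU(0,s)\Big([W(s),A_s]+\theta\lambda\sum_{a'}[X_{a'}(s),A_s]\phi_{a'}(s)\Big)\sU(s,0).
\end{equation*}
The operator $A_s$ is $\tau$-local. Hence $\|[W,A_s]\|\le K\tau^d2^{-n}$ and $\sum_{a'}\|[X_{a'},A_s]\|\le K\tau^d$.

Let $O$ be any spin operator and $\Phi=\sU(s,0)O\Psi$. Two applications of Eq.~(\ref{eq:pull}) give $\|\phi^-_{a'}\Phi\|\le2\lambda B\|O\|$. Also $\|\phi^+_{a'}\Phi\|^2=\|\phi^-_{a'}\Phi\|^2+C(0)\|\Phi\|^2$. Therefore
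\begin{equation}
\|(\sX_a(u)-Z_a(u))O\Psi\|\le K\eta\|O\|,\qquad\eta=B\lambda\tau^{d+1}\le K .
\label{eq:vertex}
\end{equation}
Both $\sX_a(u)$ and $Z_a(u)$ are $\tau$-local. We split $G$ as in (L2) and use Eq.~(\ref{eq:vertex}) with $O=1$ and $O=G'$. By Eq.~(\ref{eq:tau}),
\begin{equation}
\|[\sX_a(u)-Z_a(u),G]\Psi\|\le K\tau^d\eta^{1/2}\Lip G\le K\sqrt B\,\tau^{-1}\Lip G .
\label{eq:vertex2}
\end{equation}
Since $\hat X_a$ is 1-local, we also have
\begin{equation}
\|[Z_a(u),G]\|=\|[\hat X_a(u),\alpha_{-u}(G)]\|\le K\Lip_\tau G .
\label{eq:ZG}
\end{equation}

\textit{Step 3: the errors in Eq.~(\ref{eq:exact}).} We state them per bath and in units of $\lambda^2\Lip_\tau G$.

The commutator $[\sX_a(u),G]$ is anti-Hermitian. By Eqs.~(\ref{eq:vertex2}) and (\ref{eq:ZG}), the expectation in Eq.~(\ref{eq:exact}) is thus at most $K\Lip_\tau G$ in modulus, for every $u'$. The times $u'<-\tau$ contribute at most
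\begin{equation*}
K\int_0^\infty|C(s)|\min(s,\tau)\,ds\le KB\tau^{1-\vartheta}.
\end{equation*}

Inside the window we replace both factors $\sX_a$ by $Z_a$. By Eqs.~(\ref{eq:vertex})--(\ref{eq:ZG}), this costs at most $KB\tau\cdot\sqrt B/\tau=KB^{3/2}$.

We then insert the Fourier series of $\hat X_a$, which converges in mean square. At fixed $s=u-u'$ this produces the integrals
\begin{equation*}
C_m(s)\int_{s-\tau}^0du\,e^{i(m'-m)\Omega u}\big\langle[\alpha_u(X_{a,m'}^\dagger),G]\,\alpha_{u-s}(X_{a,m})\big\rangle .
\end{equation*}
The terms with $m=m'$ give $\cL^\dagger$. For $m\ne m'$ we deform the contour to ${\rm Im}\,u=b\,{\rm sgn}(m'-m)$. By Eq.~(\ref{eq:fourier}), the argument for Eq.~(\ref{eq:ZG}) applies along the new contour. These terms contribute at most
\begin{equation*}
KB\sum_{m\ne m'}\frac{(|m-m'|\Omega)^{-1}+\tau e^{-b|m-m'|\Omega}}{(1+|m|)(1+|m'|)}\le KB .
\end{equation*}
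Altogether,
\begin{equation}
\big|\Tr G(\partial_\theta\varrho_\theta-2\theta\lambda^2\cL\varrho_\theta)\big|\le KN\lambda^2B^2\tau^{1-\vartheta}\Lip_\tau G .
\label{eq:flow}
\end{equation}

\textit{Step 4: integration.} Let $G_p=e^{p\lambda^2\cL^\dagger}G$ and $O=\alpha_u(P)$ with $|u|\le\tau$. The semigroup contracts the operator norm, and (L3) applies to $\cL^\dagger$ with $w=KB\tau$. Duhamel's formula for $[O,G_p]$ gives
\begin{equation*}
\|[O,G_p]\|\le\|[O,G]\|+K\lambda^2B\tau^{2d+1}\int_0^p\Lip G_{p'}\,dp' .
\end{equation*}
As $\lambda^2B\tau^{2d+1}\le K$, Gronwall's inequality yields $\Lip_\tau G_p\le K\Lip_\tau G$ for $0\le p\le1$. The lemma follows by using Eq.~(\ref{eq:flow}) to bound $\partial_\theta\Tr(G_{1-\theta^2}\varrho_\theta)$ and integrating over $\theta$.
\end{proof}

\subsection{Entropy production}

For a state $\vs$ we measure the violation of detailed balance by
\begin{equation}
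\Sigma(\vs)=\frac1\tau+\frac1{N\tau}\sum_a\int\frac{d\omega}{2\pi}\hat C(\omega)\,
\big\|A_{a,0}(\omega)\sqrt\vs-e^{-\beta\omega/2}\sqrt\vs\,A_{a,0}(\omega)\big\|_{\rm HS}^2 .
\label{eq:Sigma}
\end{equation}
The following estimate plays the role of Spohn's inequality~\cite{spohn}, although $\cL$ need not have $\sigma$ as a stationary state.

\begin{lemma}
\label{lem:production}
Let $\vs_p=e^{p\lambda^2\cL}\varrho_0$. For $0\le p\le1$,
\begin{equation}
\cF(\vs_1)\le\cF(\vs_p)-\lambda^2\tau\int_p^1\Sigma(\vs_{p'})\,dp'+K\lambda^2\tau\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that $\varrho_0$, and hence every $\vs_p$, has full rank. We first compute the change of energy from Eq.~(\ref{eq:lindblad}). At fixed $u-u'$ the integrand of $[H_*,I]$ is a derivative in $u$, so $\|[H_*,I]\|\le2B\|X_{a,m}\|^2$. An integration by parts gives
\begin{equation*}
[H_*,A(\omega)]=-\omega A(\omega)-i\big[e^{i\omega u}\alpha_u(X_{a,m})\big]_{u=-\tau}^0 .
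\end{equation*}
After the integration over $\omega$, each boundary term is a single time integral of $C_m$ against operators of norm at most $\|X_{a,m}\|^2$. Thus
\begin{equation}
\Big\|\cL^\dagger_{a,m}H_*+\int\frac{d\omega}{2\pi}\,\omega\,\hat C(\omega+m\Omega)A^\dagger A\Big\|\le KB\|X_{a,m}\|^2 .
\end{equation}
We take matrix elements in an eigenbasis of $\vs_p$, with eigenvalues $r_j$, and add the change of entropy:
\begin{equation}
-\frac N{\lambda^2}\frac{d\cF(\vs_p)}{dp}\ge\sum_{a,m}\int\frac{d\omega}{2\pi}\hat C(\omega+m\Omega)\sum_{j,k}|A_{jk}|^2\,r_k\ln\frac{r_k}{r_je^{-\beta\omega}}-KNB .
\label{eq:dF}
\end{equation}

For $m=0$ we use $x\ln(x/y)\ge x-y+(\sqrt x-\sqrt y)^2$ with $x=r_k$ and $y=r_je^{-\beta\omega}$. The terms $x-y$ integrate to zero, because $A_{a,0}(\omega)^\dagger=A_{a,0}(-\omega)$ and $e^{-\beta\omega}\hat C(\omega)=\hat C(-\omega)$. The squares sum to $N\tau\Sigma-N$.

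For $m\ne0$ we use $r_k\ln(r_k/r_j)\ge-r_j$. The sidebands of bath $a$ then contribute at least
\begin{equation}
-K\sum_{m\ne0}\int d\omega\,(1+|\omega|)\,\hat C(\omega+m\Omega)\Tr\vs_p\{A,A^\dagger\}.
\label{eq:side}
\end{equation}
For $\pm\omega\ge0$ a contour shift gives
\begin{equation*}
\Big\|A(\omega)-e^{-b|\omega|}\int_{-\tau}^0e^{i\omega u}\alpha_{u\pm ib}(X_{a,m})\,du\Big\|\le\frac K{(1+|m|)(1+|\omega|)} .
\end{equation*}
The remainder contributes at most $KC(0)\le KB$ to the modulus of (\ref{eq:side}). By Plancherel's theorem, the shifted integral contributes at most
\begin{equation*}
\frac{K\epsilon_{\rm sb}}{(\zeta+1/\Omega)^2}\sum_\pm\int_{-\tau}^0du\sum_mm^2\Tr\vs_p\big\{\alpha_{u\pm ib}(X_{a,m}),\alpha_{u\pm ib}(X_{a,m})^\dagger\big\}.
\end{equation*}
Parseval's identity for $\partial_t\hat X_a$ and Eq.~(\ref{eq:dressed}) bound this by $K\tau\epsilon_{\rm sb}$. Since $B/\tau\le\epsilon$, integration of Eq.~(\ref{eq:dF}) proves the lemma.
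\end{proof}

\subsection{Summation over the windows}

Let $\rho_{\rm in}$ and $\rho_{\rm out}=\varrho_1$ be the true states at the two ends of a window. The states $\rho_{\rm in}$ and $\varrho_0$ have the same entropy, so Lemma~\ref{lem:magnus}(ii) gives $\cF(\varrho_0)\le\cF(\rho_{\rm in})+K2^{-n}\tau$. Lemma~\ref{lem:entropy} with $\delta=\lambda^2$ and Lemma~\ref{lem:window} give
\begin{equation*}
\cF(\rho_{\rm out})\le\cF(\vs_1)+K\lambda^2B^2\tau^{1-\vartheta}\ln(e/\lambda)\le\cF(\vs_1)+K\lambda^2\tau B^2\lambda^\kappa .
\end{equation*}
With Lemma~\ref{lem:production} we obtain the free-energy balance of the exact dynamics:
\begin{align}
\cF(\rho_{\rm out})&\le\cF(\rho_{\rm in})-\lambda^2\tau\int_0^1\Sigma(\vs_p)\,dp+K\lambda^2\tau\epsilon,\label{eq:bal1}\\
\cF(\rho_{\rm out})&\le\cF(\vs_p)+K\lambda^2\tau\epsilon\qquad(0\le p\le1).\label{eq:bal2}
\end{align}

Consider the last $\lceil(\lambda^2\tau\sqrt{\epsilon_t})^{-1}\rceil$ windows before the observation. They fit into the elapsed time, since $\lambda^2$ times their total length is at most $\epsilon_t^{-1/2}+2\le1/\epsilon_t\le\lambda^2t$. We sum Eq.~(\ref{eq:bal1}) over them and use $0\le\cF\le K$. It follows that $\Sigma(\vs_p)\le K\sqrt{\epsilon_t}$ for some window and some $p$. We apply Eq.~(\ref{eq:bal2}) to that window and Eq.~(\ref{eq:bal1}) to the later ones. Hence there is a state $\vs$ with
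\begin{equation}
\Sigma(\vs)\le K\sqrt{\epsilon_t},\qquad
\frac1ND\big(\rho(t)\|\rho_{\rm EFG}(t)\big)\le\cF(\vs)+K\sqrt{\epsilon_t}.
\label{eq:reduction}
\end{equation}
It remains to bound $\cF(\vs)$ in terms of $\Sigma=\Sigma(\vs)$.

\section{Asymptotic states: Arbitrary temperature}
\label{anyT}

\subsection{Approximate detailed balance for local operators}

Let $A^\sharp=\alpha_{-i\beta/2}(A)$, so that $A\sqrt\sigma=\sqrt\sigma A^\sharp$. In the spirit of Ref.~\cite{bcv}, we define the defect of $A$ in the state $\vs$, and its time average:
\begin{equation}
\df(A)=\|A\sqrt\vs-\sqrt\vs A^\sharp\|_{\rm HS},\qquad
\db(A)=\frac1\tau\int_{-\tau}^0\df(\alpha_vA)\,dv .
\end{equation}
The number $\df(\alpha_vA)$ is the defect of $A$ in the state $\vs^v=e^{-ivH_*}\vs e^{ivH_*}$, and $\cF(\vs^v)=\cF(\vs)$. Directly from the definition, $\db$ is a seminorm with
\begin{align}
&\db(A)\le\|A\|+\|A^\sharp\|,\qquad \db(AA')\le\|A\|\,\db(A')+\db(A)\,\|A'^\sharp\|,\nonumber\\
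&\db(\alpha_uA)\le\db(A)+|u|\tau^{-1}(\|A\|+\|A^\sharp\|).
\label{eq:rules}
\end{align}

At low temperature $\|A^\sharp\|$ need not be bounded uniformly in $N$. We therefore use filtered operators,
\begin{equation}
A[f]=\int f(u)\,\alpha_u(A)\,du,\qquad f_M(u)=\frac{\sin Mu}{\pi u}e^{-u^2},\qquad M\ge1 .
\end{equation}
For the filters used below, $A[f]^\sharp=\int f(u+i\beta/2)\alpha_u(A)du$. The function $f_M$ has three properties that we need.

First, $|f_M^{(k)}(u+iy)|\le e^{KM}e^{-u^2/2}$ for $k\le k_0$ and $|y|\le\beta/2$. Second, its Fourier transform $\tilde f_M$ is the indicator of $[-M,M]$ convolved with a Gaussian, so Eq.~(\ref{eq:bath}) gives $|\omega^k\tilde f_M(\omega)|^2\le e^{KM}\hat C(\omega)$. Third, for an entire operator-valued function $F$,
\begin{equation}
\Big\|\int f_M(u)F(u)\,du-F(0)\Big\|\le Ke^{-bM}\sup_{|{\rm Im}\,z|\le b}\|F(z)\| .
\label{eq:filter}
\end{equation}
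To prove this, shift the contour to ${\rm Im}\,u=-b$. Then shift the part containing $e^{iMu}$ to ${\rm Im}\,u=b$, which picks up $F(0)$ from the pole.

Put $O_{a,k}=\ad_{H_*}^kX_{a,0}$ for $k\le k_0$. Then $O_{a,k}[f_M]=X_{a,0}[h]$ with $h=i^kf_M^{(k)}$. Write $h(u)=\int\tilde h(\omega)e^{i\omega u}d\omega/2\pi$, and integrate the operator inside the norm in Eq.~(\ref{eq:Sigma}) against $\tilde h(\omega)e^{-i\omega v}/2\pi$. The result is
\begin{equation*}
\int_{-\tau}^0du\,\big[h(u-v)\,\alpha_u(X_{a,0})\sqrt\vs-h(u-v+i\beta/2)\sqrt\vs\,\alpha_u(X_{a,0})\big].
\end{equation*}
If the integral ran over the whole line, its norm would be $\df(\alpha_vO_{a,k}[f_M])$. For $v\in[-\tau,0]$ the missing part has norm at most $e^{KM}(e^{-v^2/2}+e^{-(v+\tau)^2/2})$. Plancherel's theorem in $v$, the second property of $f_M$ and the Cauchy-Schwarz inequality now give
\begin{equation}
\sum_{a,k}\db(O_{a,k}[f_M])\le e^{KM}N\sqrt\Sigma .
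\label{eq:gen}
\end{equation}

Lemma~\ref{lem:magnus}, Eq.~(\ref{eq:nested}) and Cauchy's estimate imply
\begin{equation}
\|O_{a,k}-\ad_{\bar H}^k\bar X_a\|_{2,i}\le KT,\qquad
\|\alpha_z(O_{a,k})\|\le K\quad(|{\rm Im}\,z|\le3b/2).
\label{eq:Oak}
\end{equation}
Let $P^M$ be the polynomial of (A3) for $P$, evaluated at the operators $O_{a,k}[f_M]$. Equations~(\ref{eq:rules}) and (\ref{eq:filter})--(\ref{eq:Oak}) yield
\begin{equation}
\|P^M-P\|\le K(T+e^{-bM}),\quad\|(P^M)^\sharp\|\le e^{KM},\quad\sum_P\db(P^M)\le e^{KM}N\sqrt\Sigma .
\label{eq:PM}
\end{equation}

\subsection{From detailed balance to the free energy}

The next lemma is a quantitative counterpart of Araki's theorem that the Kubo-Martin-Schwinger condition implies the variational principle~\cite{araki}.

\begin{lemma}
\label{lem:block}
For every integer $\ell\ge2$,
\begin{equation}
\cF(\vs)\le K\frac{\ln\ell}\ell+e^{K\ell^{2d}}(\sqrt\Sigma+T).
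\end{equation}
\end{lemma}

\begin{proof}
Suppose first that the side of the lattice is at least $\ell$. We divide it into boxes $R$ with sides between $\ell$ and $2\ell$. Let $H_R$ collect the Pauli terms of $H_*$ inside $R$, and $H_\partial$ those that meet both $R$ and its complement $R^c$. Equation~(\ref{eq:nested}) gives $\|\alpha_{iy}(Q)\|\le2e^{|Q|}$ for $|y|\le b$. Summing over the terms of $H_\partial$ and using $\|H_*\|_5\le4$,
\begin{equation}
\|\alpha_{iy}(H_\partial)\|\le8\sum_{i\in R}e^{-4\dist(i,R^c)}\le K\ell^{d-1}.
\label{eq:boundary}
\end{equation}
The same sum shows that $\|H_*-\sum_RH_R\|\le KN/\ell$.

Let $\sigma_R$ be the Gibbs state of $H_R$ and define
\begin{equation*}
D_R(\rho)=D(\rho\|\sigma_R\otimes\Tr_R\rho)=-S(R|R^c)_\rho+\beta\Tr\rho H_R+\ln\Tr_Re^{-\beta H_R}\le K|R| .
\end{equation*}
Here $S(R|R^c)$ is the conditional entropy. Strong subadditivity gives $S(\rho)\ge\sum_RS(R|R^c)_\rho$. Hence, for every $v$,
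\begin{equation}
\cF(\vs)=\cF(\vs^v)\le\frac1N\sum_RD_R(\vs^v)+\frac K\ell .
\label{eq:ssa}
\end{equation}
We bound $D_R(\vs^v)$ by constructing a nearby state that is dominated by a moderate multiple of $\sigma_R\otimes\Tr_R\vs^v$.

\textit{Construction.} Let $|j\rangle$ be the eigenvectors of $H_R$, with energies $E_j$ and Gibbs weights $q_j$, and let $e_{jk}=|j\rangle\langle k|$. The operator $\Gamma_u=e^{iuH_*}e^{-iu(H_*-H_\partial)}$ obeys $\partial_u\Gamma_u=i\alpha_u(H_\partial)\Gamma_u$ and is unitary for real $u$. By Eq.~(\ref{eq:boundary}), $\|\Gamma_z^{\pm1}\|\le e^{K\ell^{d-1}}$ for $|{\rm Im}\,z|\le b$. Set
\begin{equation*}
\tilde e_{kj}=\int f_{M'}(u)\,\Gamma_ue_{kj}\Gamma_u^{-1}du=e_{kj}[h],\qquad h(u)=f_{M'}(u)e^{-i(E_k-E_j)u}.
\end{equation*}
Then
\begin{equation*}
\sum_{j,k}q_ke_{jk}\tilde e_{kj}=\int f_{M'}(u)\,\Tr_R(\sigma_R\Gamma_u)\,\Gamma_u^{-1}du .
\end{equation*}
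We take $M'=K\ell^{d-1}\ln\ell$ with $K$ large. By Eq.~(\ref{eq:filter}), the last operator is then within $1/\ell$ of the identity. Consequently $\psi=\sum_{j,k}q_ke_{jk}\sqrt{\vs^v}\,\tilde e_{kj}^\sharp$ satisfies
\begin{equation}
\|\psi-\sqrt{\vs^v}\|_{\rm HS}\le\eta_R(v):=\frac1\ell+\sum_{j,k}\df(\alpha_v\tilde e_{kj}).
\end{equation}

\textit{Domination.} Since $e^{\beta(E_k-E_j)/2}=\sqrt{q_j/q_k}$, we can write
\begin{equation}
\psi=\sum_{j,k}\big(\sqrt{q_j}\,e_{jk}\sqrt{\vs^v}\big)V_{jk},\qquad
V_{jk}=\int f_{M'}(u+i\beta/2)\,\Gamma_u\sqrt{q_k}\,e_{kj}\Gamma_u^{-1}du .
\label{eq:rowcol}
\end{equation}
This is a row of operators times a column. For real $u$ the column with entries $\Gamma_u\sqrt{q_k}e_{kj}\Gamma_u^{-1}$ is an isometry, so the column $(V_{jk})$ has norm at most $e^{KM'}$. The row times its adjoint is $\sigma_R\otimes\Tr_R\vs^v$. Therefore
\begin{equation}
\psi\psi^\dagger\le e^{KM'}\,\sigma_R\otimes\Tr_R\vs^v .
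\end{equation}

Suppose $\eta_R(v)\le1/2$, and let $\vs'=\psi\psi^\dagger/\Tr\psi\psi^\dagger$. Then $\|\vs'-\vs^v\|_{\rm tr}\le4\eta_R(v)$. Operator monotonicity of the logarithm gives
\begin{equation*}
D_R(\vs')\le D(\vs'\|\sigma_R\otimes\Tr_R\vs^v)\le KM' .
\end{equation*}
By the Alicki-Fannes-Winter inequality~\cite{winter}, the values of $S(R|R^c)$ in two states $\rho,\rho'$ differ by at most $(|R|\,\|\rho-\rho'\|_{\rm tr}+2)\ln2$. Thus
\begin{equation}
D_R(\vs^v)\le KM'+K|R|\,\eta_R(v).
\label{eq:DR}
\end{equation}
For $\eta_R(v)>1/2$ this bound is trivial.

\textit{The defects.} We expand $e_{kj}$ in its $4^{|R|}$ Pauli strings and replace each factor $P$ by $P^M$. By Eqs.~(\ref{eq:rules}) and (\ref{eq:PM}), the resulting operator $e'$ obeys
\begin{align*}
&\|e'-e_{kj}\|\le e^{K\ell^d}(T+e^{-bM}),\qquad\|e'\|+\|e'^\sharp\|\le e^{KM\ell^d},\\
&\db(e')\le e^{KM\ell^d}\sum_{P\in R}\db(P^M).
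\end{align*}
Moreover $|h(u+iy)|\le e^{K\ell^d}e^{-u^2/2}$ for $|y|\le\beta/2$. We apply the first rule of Eq.~(\ref{eq:rules}) to $(e_{kj}-e')[h]$ and the third to $e'[h]$:
\begin{equation*}
\sum_{j,k}\db(\tilde e_{kj})\le e^{K\ell^d}(T+e^{-bM})+e^{KM\ell^d}\Big(\frac1\tau+\sum_{P\in R}\db(P^M)\Big).
\end{equation*}
Let $M$ be a large multiple of $\ell^d$, and let $\bar\eta_R$ be the average of $\eta_R(v)$ over $[-\tau,0]$. Equation~(\ref{eq:PM}) and $1/\tau\le\sqrt\Sigma$ give
\begin{equation}
\frac1N\sum_R|R|\,\bar\eta_R\le\frac2\ell+e^{K\ell^{2d}}(\sqrt\Sigma+T).
\label{eq:etabar}
\end{equation}
Inserting Eq.~(\ref{eq:DR}) into Eq.~(\ref{eq:ssa}) and averaging over $v$ proves the claim.

If the side of the lattice is less than $\ell$, we use the whole lattice as a single box. Then $\Gamma_u=1$, and Eq.~(\ref{eq:rowcol}) shows that $\psi$ is a multiple of $\sqrt\sigma$. Hence $\|\vs-\sigma\|_{\rm tr}\le4\bar\eta_R$, and Fannes' inequality gives $\cF(\vs)\le K\bar\eta_R\ln(e+1/\bar\eta_R)$. Since $\bar\eta_R\ge1/\ell$, Eq.~(\ref{eq:etabar}) again proves the claim.
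\end{proof}

Let $x=\epsilon_t+1/\Omega$. By Eq.~(\ref{eq:reduction}), $\sqrt\Sigma+T\le Kx^{1/4}$. For small $x$ we take $\ell=\lfloor c\,(\ln(1/x))^{1/(2d)}\rfloor$, with $c$ so small that $e^{K\ell^{2d}}\le x^{-1/8}$. Lemma~\ref{lem:block} and Eq.~(\ref{eq:reduction}) then give part (a) of the theorem. For $x$ bounded away from zero, part (a) follows from $\cF\le K$.

\section{Asymptotic states: High temperature}
\label{highT}

Let $\beta\le\beta_0\le b$. By Eq.~(\ref{eq:reduction}), part (b) follows once we show $\cF(\vs)\le K\Sigma^c$. We may assume that $\Sigma$ is small. Equation~(\ref{eq:nested}) bounds $\|\alpha_z(P)-P\|_{3,i}$ by an absolute constant times $|z|$ for $|z|\le b$. We can thus choose $\beta_0$ so that $\|P^\sharp\|\le e$.

\subsection{Removal of the filter}

Equations~(\ref{eq:filter}) and (\ref{eq:Oak}) now apply to $O_{a,k}^\sharp$ as well as to $O_{a,k}$. Hence $\db(O_{a,k}-O_{a,k}[f_M])\le Ke^{-bM}$. Choosing $M=c\ln(1/\Sigma)$ in Eq.~(\ref{eq:gen}) gives $\sum_{a,k}\db(O_{a,k})\le KN\Sigma^c$.

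Let $P^\infty$ be the polynomial of (A3) evaluated at the $O_{a,k}$. Then $\sum_P\db(P^\infty)\le KN\Sigma^c$ and $\|P^\infty-P\|_{2,i}\le KT$, where $i$ is the site of $P$. For a Pauli string the product rule gives $\db(Q)\le e^{|Q|}\sum_{P'}\db(P')$, the sum being over its factors. For any spin operator it follows that
\begin{equation}
\db(A)\le\|A\|_{2,i}\sum_{P'}e^{-\dist(i,P')}\,\db(P').
\label{eq:expand}
\end{equation}
With $A=P-P^\infty$ we obtain $\sum_P\db(P)\le KN\Sigma^c+KT\sum_P\db(P)$. For $\Omega$ above a constant the last term can be absorbed on the left, so
\begin{equation}
\sum_P\db(P)\le KN\Sigma^c .
\label{eq:dP}
\end{equation}
This absorption is the reason why no power of $1/\Omega$ appears in part (b).

\subsection{An auxiliary Gibbs sampler}

As a tool we use a Lindblad generator with exact detailed balance, of the kind constructed in Refs.~\cite{ckg,dll}. The contraction argument follows Refs.~\cite{rfa,blmt}. Let $\cK=\sum_P\cK_P$ with $\cK_P\rho=L_P\rho L_P^\dagger-J_P\rho-\rho J_P^\dagger$, where
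\begin{equation}
L_P=\alpha_{i\beta/4}(P),\qquad
J_P=\int\frac{du}{\beta\cosh(2\pi u/\beta)}\,\alpha_u\big(P\,\alpha_{i\beta/2}(P)\big).
\end{equation}
We have $P\alpha_{i\beta/2}(P)=\alpha_{i\beta/4}(L_P^\dagger L_P)$, and the kernel has the Fourier transform $1/[2\cosh(\beta\omega/4)]$. Therefore
\begin{equation*}
J_P+J_P^\dagger=L_P^\dagger L_P,\qquad L_P^\sharp=L_P^\dagger,\qquad J_P^\sharp=J_P^\dagger .
\end{equation*}
The first identity shows that $\cK_P$ is a Lindblad generator.

If we replace $L_P\sqrt\vs$ by $\sqrt\vs L_P^\dagger$ and $J_P\sqrt\vs$ by $\sqrt\vs J_P^\dagger$ in $\cK_P\vs$, and likewise their adjoints, the three terms cancel. Thus $\cK_P\sigma=0$ and $\|\cK_P\vs\|_{\rm tr}\le K[\df(L_P)+\df(J_P)]$. The same holds for $\vs^v$ with its own defects. Equations~(\ref{eq:rules}), (\ref{eq:expand}) and (\ref{eq:dP}) give $\sum_P[\db(L_P)+\db(J_P)]\le KN\Sigma^c$. Hence there is a $v$ with
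\begin{equation}
\sum_P\|\cK_P\vs^v\|_{\rm tr}\le KN\Sigma^c .
\label{eq:almost}
\end{equation}

The adjoint generator can be written as
\begin{equation*}
\cK_P^\dagger G=(PGP-G)+[L_P^\dagger-P,G]L_P+[P,G](L_P-P)-[J_P^\dagger-\tfrac12,G].
\end{equation*}
By Eq.~(\ref{eq:LR}), the operators $(L_P-P)/\beta$ and $(J_P-\frac12)/\beta$ are 1-local, with constants that depend only on $d$. Summing over the three Pauli operators at site $j$ gives $\cK_j^\dagger=-4(1-\mathbb E_j)+\cM_j$. Here $\cM_j$ has the form required in (L3), with $\tau=1$ and weight of order $\beta$.

Let $G_s=e^{s\cK^\dagger}G$ and let $P$ act on site $i$. The map $[P,\cdot\,]$ commutes with $\mathbb E_j$ for $j\ne i$ and vanishes on the range of $\mathbb E_i$. By (L2) and (L3),
\begin{equation*}
\Big\|\partial_s[P,G_s]-\Big(\sum_{j\ne i}\cK_j^\dagger-4\Big)[P,G_s]\Big\|\le K_d\,\beta\Lip G_s ,
\end{equation*}
where $K_d$ depends only on $d$. The operator $\sum_{j\ne i}\cK_j^\dagger$ generates contractions. For $\beta_0\le2/K_d$, Gronwall's inequality gives $\Lip G_s\le e^{-2s}\Lip G$. In particular $G_s$ converges to $\Tr\sigma G$ times the identity.

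The splitting of (L2), with $\eta=\|\cK_P\vs^v\|_{\rm tr}$, yields $|\Tr G_s\cK_P\vs^v|\le K\eta^{1/2}\Lip G_s$. With Eq.~(\ref{eq:almost}) and the Cauchy-Schwarz inequality,
\begin{equation}
|\Tr G(\vs^v-\sigma)|\le\int_0^\infty ds\sum_P|\Tr G_s\cK_P\vs^v|\le KN\Sigma^c\Lip G .
\end{equation}
Finally we apply Lemma~\ref{lem:entropy} to $\rho=\vs^v$ and $\rho'=\sigma$, with its parameter $\tau$ equal to one and $\delta=\Sigma$. This gives $\cF(\vs)\le K\Sigma^c\ln(2/\Sigma)+\Sigma$. Decreasing $c$ absorbs the logarithm and completes the proof of the theorem.

\section{Conclusion and Discussion}
\label{conclusion}

We have shown that the exact dynamics of a rapidly driven spin lattice with local heat baths brings the free-energy density close to that of the effective Floquet-Gibbs state, and keeps it there. The coupling must be weak compared with the local energy scale, dissipation must exceed the exponentially small bound on the heating rate, and sideband transitions must be rare. None of these requirements involves the size of the system. In this sense the conjecture of Ref.~\cite{shirai} holds in every dimension and at every temperature.

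The result has limits. The constants are far from optimal, and the frequencies simulated in Ref.~\cite{shirai} lie below the range of the theorem. Strong driving is covered only when it acts on single sites. At phase coexistence a small relative entropy per site does not determine the weights of the phases. We expect that metastability enforces a logarithmic dependence on time in part (a) for $d\ge2$, and that a power law holds for chains at all temperatures, but we have proved neither statement.

One further question concerns the effective temperature. Reference~\cite{shirai} found $\beta_{\rm eff}/\beta=0.946$ for a commuting coupling with $\omega_c\gg\Omega$, and $0.99$ for $\omega_c\ll\Omega$. Equation~(\ref{eq:ohmic}) bounds the sidebands by $K/\Omega$ in the first case and by an exponential in the second. This suggests that sidebands cause the larger shift. To establish it one would need a matching lower bound.

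\appendix

\section{Truncated Magnus expansion}
\label{app:magnus}

Two Pauli strings commute unless their supports overlap, and in that case $|QQ'|\le|Q|+|Q'|$. With $xe^{-\nu x}\le1/(e\nu)$ this gives $\|[A,A']\|_{\mu-\nu}\le4(e\nu)^{-1}\|A\|_\mu\|A'\|_\mu$. We iterate $j$ times with $\nu=1/j$ and use $(j/e)^j\le j!$. For $\mu\ge1$ the result is
\begin{equation}
\|[A_1,[A_2,\dots[A_j,A']\dots]]\|_{\mu-1}\le4^jj!\,\|A_1\|_\mu\cdots\|A_j\|_\mu\,\|A'\|_\mu .
\label{eq:nested}
\end{equation}
The same bound holds when $A'$ and the left side are measured in $\|\cdot\|_{\mu,i}$ and $\|\cdot\|_{\mu-1,i}$.

The term $\Theta_k(t)$ is a sum of $k!$ nested commutators of $k$ factors $H_{\rm S}$, with coefficients of modulus at most one, integrated over $t>t_1>\dots>t_k>0$~\cite{blanes,kms}. For $t\le T$ and $k\le n$ we get
\begin{equation*}
\|\partial_t\Theta_k(t)\|_5\le k!\,(4T)^{k-1}\le(4nT)^{k-1}\le4^{1-k}.
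\end{equation*}
Thus $\Theta(t,z)=\sum_{k\le n}z^k\Theta_k(t)$ obeys $\|\partial_t\Theta\|_5\le4$ and $\|\Theta\|_5\le4T$ for $|z|\le2$. This gives $\|H_*\|_5\le4$. Summing the terms with $k\ge2$ and using $k!\le2n^{k-2}$ gives $\|H_*-\bar H\|_5\le KT$.

The generator of $e^{-i\Theta(t,z)}$ is
\begin{equation*}
H'(t,z)=\sum_{j\ge0}\frac{(-i)^j}{(j+1)!}\ad_\Theta^j\,\partial_t\Theta,\qquad \|H'\|_4\le4\sum_{j\ge0}(16T)^j\le8 .
\end{equation*}
By the definition of the Magnus series, $zH_{\rm S}(t)-H'(t,z)$ is $O(z^{n+1})$ at $z=0$. It is analytic and has norm at most $10$ for $|z|\le2$. The Schwarz lemma shows that $W(t)=H_{\rm S}(t)-H'(t,1)$ satisfies $\|W\|_4\le10\cdot2^{-n-1}$. We extend $W$ and $Y(t)=e^{-i\Theta(t,1)}e^{iH_*t}$ periodically from $[0,T)$. Since $Y(T)=1$, this proves (i).

For (ii), the operator $E(t)=e^{-i\Theta(t,1)}H_*e^{i\Theta(t,1)}$ is conserved under $H_{\rm S}-W$ and equals $H_*$ at $t=0$ and $t=T$. Equation~(\ref{eq:nested}) gives $\|E\|_4\le8$. Under $H_{\rm S}$ its expectation changes at a rate at most $\|[W,E]\|\le N\|[W,E]\|_3\le KN2^{-n}$.

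For (iii) and $0\le t\le T$, write $\alpha_z(\hat X_a(t))=\alpha_{z-t}(e^{i\Theta(t,1)}X_a(t)e^{-i\Theta(t,1)})$. We expand both conjugations in nested commutators, starting from $\|X_a\|_{5,i}\le K$. By Eq.~(\ref{eq:nested}) they are dominated by geometric series with ratios $16T$ and $16|z-t|<1/2$. This proves the first bound in Eq.~(\ref{eq:dressed}). Omitting the terms of order zero at $z=0$ proves the third. For the second we differentiate term by term. The derivative of $X_a$ costs $K\zeta\Omega$. The derivatives of $\Theta$ and $z-t$ are bounded and only add a factor $j$ at order $j$.

\section{Locality estimates}
\label{app:local}

We use the Lieb-Robinson bound for time-dependent interactions~\cite{nsy}. Suppose that the terms containing any two sites $i,j$ have total norm at most $Ke^{-2\dist(i,j)}$. Let $A$ and $A'$ be bounded, with disjoint supports $S$ and $S'$, and let $A(u)$ be the evolution of $A$ over a time $|u|$. Then
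\begin{equation*}
\|[A(u),A']\|\le K\|A\|\|A'\|e^{K|u|}\sum_{i\in S,\,j\in S'}e^{-\dist(i,j)} .
\end{equation*}
The on-site Hilbert spaces may be infinite-dimensional. For the total Hamiltonian we count each bath as part of its site. The unbounded couplings are then on-site terms. Passing to their interaction picture changes neither the supports nor the norms of the other terms, so the bound applies for any $\lambda(u)$.

For a 1-local spin operator $A$ we apply the bound to $A^{[r/2]}$ and average over the Pauli strings beyond distance $r$. This gives
\begin{equation}
\|A(u)-A(u)^{[r]}\|\le K\min\{1,e^{K|u|-cr}\}.
\label{eq:LR}
\end{equation}
Since $\min\{1,x\}\le x^{1/\tau}$, (L1) follows.

A $\tau$-local operator is a sum of shells, $A=\sum_{k\ge1}A_k$, with $A_1=A^{[\tau]}$ and $A_k=A^{[k\tau]}-A^{[(k-1)\tau]}$. The shell $A_k$ has norm at most $Ke^{-ck}$ and commutes with the spins outside the ball $S_k$ of radius $k\tau$. Telescoping over sites gives $\|G-\mathbb E_SG\|\le|S|\Lip G$, and also $\Lip\mathbb E_SG\le\Lip G$. Hence
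\begin{equation}
\|[A_k,G]\|=\|[A_k,G-\mathbb E_{S_k}G]\|\le K(k\tau)^de^{-ck}\Lip G .
\label{eq:shell}
\end{equation}
Summation over $k$ proves the first claim of (L2). For the second, take $G''=\mathbb E_{S_{k_1}}G$ with $k_1=\lceil K\ln(e+1/\eta)\rceil$. Then $\|G'\|\le K(k_1\tau)^d\Lip G$, and only the shells $k>k_1$ contribute to $[A,G'']$.

For (L3), a single map $G\mapsto A[A',G]A''$ contributes
\begin{equation*}
[O,A][A',G]A''+A[[O,A'],G]A''+A[A',G][O,A''].
\end{equation*}
Let $O$ be $\tau$-local at $i$, and expand the commutators with $O$ in shells. Shells $k$ and $l$ commute unless $(k+l)\tau\ge\dist(i,j)$. As in Eq.~(\ref{eq:shell}), each of the three terms is then at most $K\tau^de^{-c\dist(i,j)/\tau}\Lip G$. The sum over $j$ gives a second factor $\tau^d$.

\section{Continuity of the entropy}
\label{app:entropy}

To prove Lemma~\ref{lem:entropy} it suffices to find an invertible $\Xi\ge\rho$ with
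\begin{equation}
\ln\Tr\Xi\le\delta N,\qquad\Lip_\tau\ln\Xi\le K\ln(2\tau/\delta).
\label{eq:Xi}
\end{equation}
Indeed, operator monotonicity gives $\Tr\rho\ln\rho\le\Tr\rho\ln\Xi$. Positivity of the relative entropy gives $\Tr\rho'\ln\rho'\ge\Tr\rho'\ln\Xi-\ln\Tr\Xi$. The lemma then holds with $G=\ln\Xi+\beta H_*$, because $\Lip_\tau H_*=\Lip H_*\le K$. The use of smoothing to make a logarithm Lipschitz is familiar from classical information theory~\cite{pw}.

We first choose an alphabet of Hermitian unitaries. It contains all $P$, and the operators ${\rm sgn}(\alpha_u(P)^{[\tau^2]})$ for integers $|u|\le\tau+1$, with ${\rm sgn}\,0=1$. By (L1), the truncated operator is within $Ke^{-c\tau}$ of $\alpha_u(P)$. Its spectrum is therefore that close to $\pm1$, and it is that close to its sign. By the estimates leading to Eq.~(\ref{eq:shell}), the corresponding letter $w$ satisfies
\begin{equation}
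\|[\alpha_u(P)-w,G]\|\le K\tau^{2d}e^{-c\tau}\Lip G\le K\Lip G
\label{eq:letter}
\end{equation}
for every $G$. To each letter we assign the ball of radius $\tau^2$ around its site, and we say that two letters overlap if their balls meet. There are at most $KN\tau$ letters, and each overlaps at most $\Delta=K\tau^{2d+1}$ letters, itself included.

Let $|U|$ be the word length in the group generated by the letters. We define
\begin{equation}
\Xi=\sum_Ux^{|U|}\,U\rho\,U^\dagger,\qquad x=c\,\delta\,\tau^{-2d-1},
\end{equation}
where $c$ is so small that $2x\Delta\le\ln2$.

To bound the trace, we arrange a shortest word for $U$ in layers~\cite{cartier}. The level of a letter is one more than the highest level of an earlier letter that overlaps it, or one if there is none. Letters in the same layer do not overlap, and the sequence of layers determines $U$. Every letter beyond the first layer overlaps a letter of the preceding layer.

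Given a layer with $k$ letters, the sum over all possible next layers, with weight $2x$ per letter, is at most $(1+2x)^{\Delta k}\le2^k$. This factor turns the weight $x$ of each letter in the given layer into $2x$. Summing from the last layer to the first therefore gives $\Tr\Xi\le(1+2x)^{KN\tau}\le e^{\delta N}$ for small $c$.

The term $U=1$ shows that $\Xi\ge\rho$. The group contains all Pauli strings, so $\Xi$ is invertible. Multiplication by a letter $w$ permutes the group and changes lengths by at most one. Hence $x\,\Xi\le w\,\Xi\,w\le\Xi/x$, and operator monotonicity gives $\|[w,\ln\Xi]\|\le\ln(1/x)$.

In particular $\Lip\ln\Xi\le\ln(1/x)$. Equation~(\ref{eq:letter}) then gives $\Lip\alpha_u(\ln\Xi)\le K\ln(1/x)$ for integers $|u|\le\tau+1$. Intermediate times follow from (L1) and (L2) at scale one. This proves Eq.~(\ref{eq:Xi}).

\section*{References}
\begin{thebibliography}{99}
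\bibitem{davies} Davies E B 1974 \textit{Commun. Math. Phys.} \textbf{39} 91
\bibitem{hone} Hone D W, Ketzmerick R and Kohn W 2009 \textit{Phys. Rev. E} \textbf{79} 051129
\bibitem{kms} Kuwahara T, Mori T and Saito K 2016 \textit{Ann. Phys.} \textbf{367} 96
\bibitem{mks} Mori T, Kuwahara T and Saito K 2016 \textit{Phys. Rev. Lett.} \textbf{116} 120401
\bibitem{adhh} Abanin D, De Roeck W, Ho W W and Huveneers F 2017 \textit{Commun. Math. Phys.} \textbf{354} 809
\bibitem{smm} Shirai T, Mori T and Miyashita S 2015 \textit{Phys. Rev. E} \textbf{91} 030101(R)
\bibitem{shirai} Shirai T, Thingna J, Mori T, Denisov S, H\"anggi P and Miyashita S 2016 Effective Floquet-Gibbs states for dissipative quantum systems \textit{New J. Phys.} \textbf{18} 053008 (arXiv:1511.06864)
\bibitem{review} Mori T 2023 \textit{Annu. Rev. Condens. Matter Phys.} \textbf{14} 35
\bibitem{ikeda} Ikeda T N, Chinzei K and Sato M 2021 arXiv:2107.07911
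\bibitem{cheng} Cheng Z and Potter A C 2022 arXiv:2206.07740
\bibitem{wanckel} Wanckel L and Eckardt A 2026 arXiv:2604.01291
\bibitem{scandi} Scandi M and Alhambra \'A M 2025 Thermalization in open many-body systems and KMS detailed balance, arXiv:2505.20064
\bibitem{slezak} Slezak S, Scandi M, Alhambra \'A M, Stilck Fran\c{c}a D and Rouz\'e C 2026 Polynomial-time thermalization and Gibbs sampling from system-bath couplings, arXiv:2601.16154
\bibitem{dlz} Ding Z, Li B and Zhang R 2026 arXiv:2611.03422
\bibitem{im1} Ikeuchi T and Mori T 2025 \textit{Phys. Rev. B} \textbf{112} 094309 (arXiv:2503.14916)
\bibitem{im2} Ikeuchi T and Mori T 2026 arXiv:2604.21366
\bibitem{holley} Holley R 1971 \textit{Commun. Math. Phys.} \textbf{23} 87
\bibitem{bcv} Bergamaschi T, Chen C-F and Vazirani U 2025 A structural theory of quantum metastability: Markov properties and area laws, arXiv:2510.08538
\bibitem{wyc} Wang B, Ye Q and Chen C-F 2026 arXiv:2610.01538
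\bibitem{blanes} Blanes S, Casas F, Oteo J A and Ros J 2009 \textit{Phys. Rep.} \textbf{470} 151
\bibitem{w1} De Palma G, Marvian M, Trevisan D and Lloyd S 2021 \textit{IEEE Trans. Inf. Theory} \textbf{67} 6627
\bibitem{dt} De Palma G and Trevisan D 2023 \textit{Ann. Henri Poincar\'e} \textbf{24} 4237
\bibitem{schaller} Schaller G and Brandes T 2008 \textit{Phys. Rev. A} \textbf{78} 022106
\bibitem{arakiwoods} Araki H and Woods E J 1963 \textit{J. Math. Phys.} \textbf{4} 637
\bibitem{nathan} Nathan F and Rudner M S 2020 \textit{Phys. Rev. B} \textbf{102} 115109
\bibitem{spohn} Spohn H 1978 \textit{J. Math. Phys.} \textbf{19} 1227
\bibitem{araki} Araki H 1974 \textit{Commun. Math. Phys.} \textbf{38} 1
\bibitem{winter} Winter A 2016 \textit{Commun. Math. Phys.} \textbf{347} 291
\bibitem{ckg} Chen C-F, Kastoryano M J and Gily\'en A 2023 arXiv:2311.09207
\bibitem{dll} Ding Z, Li B and Lin L 2024 arXiv:2404.05998
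\bibitem{rfa} Rouz\'e C, Stilck Fran\c{c}a D and Alhambra \'A M 2026 \textit{Phys. Rev. Lett.} \textbf{136} 060601
\bibitem{blmt} Bakshi A, Liu A, Moitra A and Tang E 2025 A Dobrushin condition for quantum Markov chains, arXiv:2510.08542
\bibitem{nsy} Nachtergaele B, Sims R and Young A 2019 \textit{J. Math. Phys.} \textbf{60} 061101
\bibitem{pw} Polyanskiy Y and Wu Y 2016 \textit{IEEE Trans. Inf. Theory} \textbf{62} 3992
\bibitem{cartier} Cartier P and Foata D 1969 \textit{Probl\`emes combinatoires de commutation et r\'earrangements} (Lecture Notes in Mathematics vol 85) (Berlin: Springer)
\end{thebibliography}

\end{document}
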